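\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem*{remark*}{Remark}

\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}\newcommand{\fl}{\mathfrak l}
\newcommand{\fc}{\mathfrak c}\newcommand{\fs}{\mathfrak s}
\newcommand{\eP}{\varepsilon_P}\newcommand{\eN}{\varepsilon_N}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ric}{Ric}
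\DeclareMathOperator{\ric}{ric}\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{The optimal gap for homogeneous expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how large an error the expanding soliton equation tolerates before a homogeneous space can have non-trivial topology. We prove that a homogeneous $n$-manifold with $|\ric+g-\mathcal L_Xg|^2<c\,n^{-3}$, where $X$ normalizes a transitive group of isometries, is a solvmanifold diffeomorphic to $\mathbb R^n$. The constant $c$ is universal and the order $n^{-3}$ is optimal.

Among solvmanifolds we find the exact threshold in every dimension: it is $12/(n(n-1)(n-2)+12)$. We also show that the negative Ricci pinching which forces a homogeneous space to be diffeomorphic to $\mathbb R^n$ has order exactly $n^{-2}$.
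\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold $(M^n,g)$ is an expanding Ricci soliton if, after rescaling,
$$\ric=-g+\mathcal L_Xg$$
for some vector field $X$. On a homogeneous space this equation determines the topology. Jablonski \cite[Thm.~1.1]{Ja} showed that a non-flat Ricci soliton with a transitive solvable group of isometries, that is, a Ricci soliton \emph{solvmanifold}, is isometric to a solvsoliton and diffeomorphic to $\mathbb R^n$. After the structural work in \cite{LL,JP,BL22}, B\"ohm and Lafuente \cite{BL23} proved the Alekseevsky conjecture, which gives the same conclusion for all homogeneous expanding solitons. Recently Chen, Chen and Zhu \cite{CCZ} showed that a space carrying an immortal homogeneous Ricci flow has Euclidean universal cover.

Negative Ricci curvature does not suffice for such conclusions, as $SL_k\mathbb R$, $k\geq3$, shows \cite{LD}. The results above do not say how far from a soliton one may go. That is the question studied here; for related pinching problems on a fixed solvable group, see \cite{LW}.

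Throughout, $M=G/H$, where $G$ is a closed, connected, transitive group of isometries. We view its Lie algebra $\fg$ as an algebra of Killing fields. If a vector field $X$ satisfies $[X,\fg]\subset\fg$, then $\mathcal L_Xg$ is $G$-invariant. We define the \emph{soliton defect} by
$$\df_G(M)=\inf\big\{\,|\ric+g-\mathcal L_Xg|^2\ :\ [X,\fg]\subset\fg\,\big\}.$$
For $G=\mathrm{Isom}(M)_0$, the admissible fields are precisely those for which $\mathcal L_Xg$ is $G$-invariant, so an expanding soliton has defect zero (compare \cite[Thm.~1.4]{Ja}). Put
$$\varrho_m=\frac{m^3-m}{12},\qquad \delta_n=\frac1{1+\varrho_{n-1}}=\frac{12}{n(n-1)(n-2)+12}.$$

\begin{thm}\label{thm:general}
There is a universal constant $c>0$ with the following property. Let $M^n=G/H$ be a homogeneous Riemannian manifold, and let $m\leq n$ be the dimension of the nilradical of $\fg$. If
$$\df_G(M)<\frac{c}{1+\varrho_m},$$
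and in particular if $\df_G(M)<c\,n^{-3}$, then $H$ is a maximal compact subgroup of $G$ and $M$ is a solvmanifold diffeomorphic to $\mathbb R^n$.
\end{thm}

\begin{remark*}
The case of zero defect is the generalized Alekseevsky conjecture, whose solution is not used in our proof. For semi-simple $G$ we have $m=0$, and the threshold does not depend on the dimension.
\end{remark*}

For the class of spaces in Jablonski's theorem we obtain the exact constant.

\begin{thm}\label{thm:solv}
Suppose that $G$ contains a connected transitive Lie subgroup which is solvable or, more generally, amenable. If $\df_G(M)<\delta_n$, then $M^n$ is a solvmanifold diffeomorphic to $\mathbb R^n$. For every $n$, this is false with any larger number in place of $\delta_n$, even for solvable $G$.
\end{thm}

The extremal examples have $m=n-1$, so both thresholds in Theorem \ref{thm:general} are optimal up to the value of $c$. We do not know whether $\delta_n$ is the exact threshold for all homogeneous spaces; see Question \ref{q}. Taking $X=0$ gives a pinching theorem.

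\begin{cor}\label{cor:pinch}
There is a universal $c'>0$ such that a homogeneous $n$-manifold whose Ricci eigenvalues all lie within $c'n^{-2}$ of $-1$ is diffeomorphic to $\mathbb R^n$. For solvmanifolds with $n\geq 3$ one may take $c'=3$. For $n\geq4$, the statement is false with any number larger than $6/((n-1)(n-2))$ in place of $c'n^{-2}$.
\end{cor}

\subsection*{Outline of the proof}
As in \cite{La10,La11,LL}, we split the equation along the nilradical and eliminate the vector field using Lauret's stratification. The number $\varrho_m$ enters as it does in Henrici's estimate for the departure of a matrix from normality \cite{He}.

Two difficulties remain. First, the orthogonal complement of the nilradical need not be a subalgebra, and the direct bound on its failure to be one is too weak for the optimal order. In Section \ref{sec:nil} we get around this by taking one implicit Euler step for a convex energy. Second, there are the non-compact simple factors of $\fg$. In Section \ref{sec:ss} we treat them by comparing their Killing fields with the differential of an equivariant harmonic map, which gives an estimate independent of the dimension. For Einstein metrics that make a Cartan decomposition orthogonal, the corresponding rigidity is due to Nikonorov \cite{Ni}. Compact factors are handled by a Bochner argument, as in \cite{JP}. The theorems are proved in Sections \ref{sec:general} and \ref{sec:solv}, and the examples are in Section \ref{sec:ex}.

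\section{Preliminaries}

We write $|\cdot|$ for the Hilbert--Schmidt norm, summing over all ordered tuples of indices, $\|\cdot\|$ for the operator norm, and $S(D)=\frac12(D+D^t)$. Symmetric operators are identified with bilinear forms. The letter $C$ denotes universal constants.

\subsection*{Nilpotent Lie algebras}
Let $\fn$ be a nilpotent Lie algebra of dimension $m\geq1$, with bracket $\nu$ and an inner product. Put $\pi(W)\nu=W\nu(\cdot,\cdot)-\nu(W\cdot,\cdot)-\nu(\cdot,W\cdot)$. The Ricci operator is determined by $\ip{\Ric_\nu,W}=\frac14\ip{\pi(W)\nu,\nu}$. Hence
\begin{equation}\label{eq:der}
\ip{\Ric_\nu,[D,D^t]}=\tfrac14|\pi(D^t)\nu|^2\geq0\qquad\text{for every derivation }D.
\end{equation}

\begin{thm}[Lauret]\label{thm:beta}
There is a positive definite symmetric operator $\beta$ on $\fn$, whose spectrum does not depend on the inner product, such that for all derivations $D$
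$$|\beta|^2=\tr\beta,\qquad \ip{\Ric_\nu,\beta}\geq0,\qquad \tr\beta D=\tr D,\qquad \ip{\beta,[D,D^t]}\geq0.$$
Moreover, there is a nilpotent bracket $\nu_\infty$ on $\mathbb R^m$ such that $\Ric_{\nu_\infty}+\Id$ is a derivation of $\nu_\infty$ with the same spectrum as $\beta$.
\end{thm}

For abelian $\fn$ take $\beta=\Id$. Otherwise $\beta=\Id+\beta_0/|\beta_0|^2$, where $\beta_0$ is the label of the stratum of $\nu$; see \cite{La10} and \cite[Thm.~3.1]{La11}. The bracket $\nu_\infty$ is the rescaled limit of the negative gradient flow of the squared norm of the moment map; see \cite{BL20}.

Given an ordered orthonormal basis of $\fn$, let $\rho=\diag(a-\frac{m+1}2)_{a=1}^m$. Then $|\rho|^2=\varrho_m$, and every matrix $D$ satisfies
\begin{equation}\label{eq:rho}
\ip{[D,D^t],\rho}=\sum_{a,b}(b-a)D_{ba}^2.
\end{equation}
We call the basis \emph{triangular} if all of $\ad\fn$ is strictly lower triangular in it.

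\begin{lemma}\label{lem:adZ}
Let $Z\in\fn$ be a unit vector, $K=\frac12|\ad Z|^2$ and $J=\frac12[\ad Z,(\ad Z)^t]$. For a triangular basis and any positive $\varrho\geq\varrho_m$,
$$\Ric_\nu(Z,Z)\geq-K,\qquad\ip{J,\rho}\geq K,\qquad 2\ip{\Ric_\nu,J}\geq|J|^2+\ip{J,\rho}^2/\varrho.$$
Furthermore, $\beta\geq(1+\varrho_{m-1})^{-1}\Id$.
\end{lemma}

\begin{proof}
We have $\Ric_\nu(Z,Z)=-K+\frac14|\ip{\nu(\cdot,\cdot),Z}|^2$, which gives the first inequality. The second follows from \eqref{eq:rho}. With $D=\ad Z$, one has $(\pi(D^t)\nu)(Z,\cdot)=-2J-\ad(D^tZ)$. Since $\pi(D^t)\nu$ is skew-symmetric, \eqref{eq:der} gives
$$\ip{\Ric_\nu,J}\geq|J+\tfrac12\ad(D^tZ)|^2.$$
Keeping only the entries on and above the diagonal yields the third inequality.

For the last claim we may assume that $\beta=\Ric_\nu+\Id$ is a derivation. Let $Z$ be a unit eigenvector for its least eigenvalue $d>0$. Then $Z\perp[\fn,\fn]$, so $K=1-d$ and $DZ=D^tZ=0$. If $K=0$ we are done. Otherwise, triangularize $D$ on $Z^\perp$ and use \eqref{eq:rho} to get $\varrho_{m-1}|J|^2\geq K^2$. As $[\beta,D]=dD$, we have $dK=\ip{\Ric_\nu,J}\geq|J|^2$. Thus $d\varrho_{m-1}\geq1-d$.
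\end{proof}

\subsection*{Splitting the equation}
The Killing form $B$ of $\fg$ is negative definite on $\fh$. Let $\fm\cong T_oM$ be the $B$-orthogonal complement of $\fh$. It contains the nilradical $\fn$. Let $\fq$ be the metric orthogonal complement of $\fn$ in $\fm$, with orthonormal basis $\{e_j\}$. The algebra $\fu=\fg/\fn$ is reductive, and we identify it with $\fh\oplus\fq$ as a vector space. It acts by Killing fields on $P=G/NH$, where $N$ is the nilradical of $G$ and $P$ has the quotient metric $g_P$. We have $T_oP=\fq$.

For $Y\in\fh\oplus\fq$ let $\theta(Y)=\ad Y|_\fn$, and put $\theta_j=\theta(e_j)$. On $\fn$ define
$$\tau=\tfrac12\sum_j[\theta_j,\theta_j^t],\qquad \Gamma=\Ric_\nu+\Id+\tau,\qquad \Lambda(Z,Z)=\tfrac14\sum_{i,j}\ip{[e_i,e_j]_\fn,Z}^2,$$
and set $\ell=\tr\Lambda$. On $\fq$ define
$$A(Y,Y)=|S(\theta(Y))|^2,\qquad \Lambda_P(Y,Y)=\tfrac12\sum_j|[Y,e_j]_\fn|^2.$$
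Then $\tr\Lambda_P=2\ell$ and, by skew-symmetry of the bracket, $\|\Lambda_P\|\leq\ell$.

By \cite[7.38]{Be}, $\Ric=\Ric^*-S(\ad X_0|_\fm)$. Here the mean curvature vector $X_0$ commutes with $\fh$, and
$$\ip{\Ric^*,W}=\tfrac14\ip{\pi(W)[\cdot,\cdot]_\fm,[\cdot,\cdot]_\fm}-\tfrac12\ip{B,W}.$$
Expanding this, and using the same formula for the unimodular algebra $\fu$, we see that the diagonal blocks of $\Ric^*+\Id$ are $\Gamma+\Lambda$ on $\fn$ and $E_P$ on $\fq$, where $E_P$ is defined by
\begin{equation}\label{eq:base}
\ric_P=-g_P+A+\Lambda_P+E_P.
\end{equation}
Set $\eP=|E_P|$ and $\eN^2=|\Gamma+\Lambda|^2-|\beta|^2$. If $\fn=0$, all quantities attached to $\fn$ are zero.

\begin{prop}\label{prop:split}
We have $\eP^2+\eN^2\leq\df_G(M)$. If $m\geq1$, then
\begin{align}
\eN^2&\geq2\ip{\Lambda,\beta}\geq 2\ell/(1+\varrho_{m-1}),\label{eq:ell}\\
\eN^2&\geq|\tau|^2+2\ip{\Ric_\nu,\tau}+2\ip{\Lambda,\tau+\beta}.\label{eq:tau}
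\end{align}
\end{prop}

\begin{proof}
Let $[X,\fg]\subset\fg$. After subtracting an element of $\fg$, the field $X$ vanishes at $o$. Then $\ric+g-\mathcal L_Xg$ corresponds to $E=\Ric^*+\Id-S(D|_\fm)$, where $D=\ad X_0-2\ad X$ is a derivation preserving $\fh$. Since $D$ is skew for $B$, it preserves $\fm$, is traceless on $\fh$, and satisfies $\ip{\Ric^*,D|_\fm}=0$. It also maps the radical into $\fn$, so $\tr D|_\fm=\tr D|_\fn$. Extending $\beta$ by zero, we get
$$|E|^2=|\Ric^*+\Id|^2-2\ip{\beta,S(D|_\fm)}+|S(D|_\fm)|^2\geq|\Ric^*+\Id|^2-|\beta|^2.$$
This proves the first claim. The identity $\eN^2=|\Gamma+\Lambda-\beta|^2+2\ip{\Ric_\nu+\tau+\Lambda,\beta}$ gives \eqref{eq:ell}. In the same way $|\Ric_\nu+\Id+\Lambda|^2\geq|\beta|^2+2\ip{\Lambda,\beta}$, and \eqref{eq:tau} follows because $\tr\tau=0$.
\end{proof}

\section{The action on the nilradical}\label{sec:nil}

\subsection*{A balanced Cartan involution}
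Write $\fu=\fz\oplus\fs$, with $\fz$ the center and $\fs$ semi-simple. The following is a homogeneous instance of the existence of harmonic metrics \cite{Co}.

\begin{lemma}
There is an $\Ad(H)$-invariant Cartan decomposition $\fs=\fk\oplus\fp$ for which the components of the $e_j$ satisfy
\begin{equation}\label{eq:bal}
\sum_j[e_j^\fk,e_j^\fp]=0.
\end{equation}
\end{lemma}

\begin{proof}
The function $\sum_jB_\fs(e_j^\fp,e_j^\fp)$ on the symmetric space of Cartan involutions $\vartheta$ is $H$-invariant. On the non-empty fixed set of $H$, it differs by a constant from $-\frac12\sum B_\fs(Y^\fs,\vartheta Y^\fs)$, with $Y$ running through the $e_j$ and a basis of $\fh$. As these $Y^\fs$ span $\fs$, the function is proper there and has a minimum. By invariance, this is a critical point on the whole symmetric space. The derivative in a direction $Z\in\fp$ is a non-zero multiple of $B_\fs(Z,\sum_j[e_j^\fk,e_j^\fp])$.
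\end{proof}

Fix this decomposition, and fix a composition series of the $\fg$-module $\fn$. Each factor is an irreducible $\fu$-module. On it, $\fz$ acts by real scalars, or by complex scalars for an invariant complex structure. So each factor has a \emph{reference} inner product for which $\fk$ acts skew-symmetrically, $\fp$ acts symmetrically, and each element of $\fz$ has scalar symmetric part.

Let $x(Y)$ be the action of $Y\in\fu$ on the orthogonal sum of the factors, and let $S_0(Y)=S(x(Y))$. Then
\begin{equation}\label{eq:xx}
[x(Y),x(Y)^t]=2x([Y^\fk,Y^\fp]).
\end{equation}
Define
$$\fz_0=\{Y\in\fz:S_0(Y)=0\},\qquad \fc=\fk\oplus\fz_0.$$
Elements of $\fh$ have no $\fp$-component and are traceless on each factor, so $\fh\subset\fc$. Our aim is to prove that $\fh=\fc$ when the defect is small. The relevant measure of the action on $\fn$ is
$$\sigma=\sum_j\big(|S(\theta_j)|^2-|S_0(e_j)|^2\big).$$

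\begin{lemma}\label{lem:sigma}
There is a triangular basis of $\fn$ with the following properties.
\begin{enumerate}
\item[(i)] $0\leq\sigma\leq\ip{\tau,\rho}$.
\item[(ii)] There is a form $R\geq0$ on $\fu/\fh=\fq$ with $\tr R=\sigma$, such that $A(Y,Y)=|S_0(Y)|^2+R(Y,Y)$ whenever $Y\in\fc$ or $Y\in\fp$.
\item[(iii)] As matrices, $S(\theta(Y))=S_0(Y)+S_1(Y)$, where $S_1$ is a linear map on $\fu/\fh$ with $|S_1|^2\leq2\sigma$ and $\ip{S_0(Z),S_1(Z)}\geq0$ for $Z\in\fp$.
\end{enumerate}
Part (i) also holds for any other inner product on $\fn$, the $\theta_j$ being kept fixed.
\end{lemma}

\begin{proof}
In each factor take a reference-orthonormal basis which is orthogonal for the inner product induced from $\fn$, ordered so that the induced squared lengths $v_a$ are non-decreasing. Normalize these vectors and lift them orthogonally to $\fn$, with the submodules spanned by final segments. This basis is triangular. The matrix $\theta(Y)$ is block lower triangular, and its diagonal blocks have entries $x_{ba}\sqrt{r_{ba}}$, where $x=x(Y)$ and $r_{ba}=v_b/v_a$. Let $\theta^-(Y)$ be the part below the diagonal blocks. Since $\tr\theta(Y)^2=\tr x^2$,
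$$|S(\theta(Y))|^2-|S_0(Y)|^2=\tfrac12\sum x_{ba}^2(r_{ba}-1)+\tfrac12|\theta^-(Y)|^2.$$
Define
$$R(Y,Y)=\tfrac12\sum x_{ba}^2(r_{ba}-1-\log r_{ba})+\tfrac12|\theta^-(Y)|^2\geq0.$$
The two expressions differ by $\frac12\ip{[x,x^t],\diag(\log v_a)}$. By \eqref{eq:xx}, this vanishes for $Y$ in $\fc$ or $\fp$, and by \eqref{eq:bal} its sum over the $e_j$ vanishes. In particular $R$ vanishes on $\fh$. This proves (ii) and $\sigma\geq0$.

As $\sum_j[x(e_j),x(e_j)^t]=0$, formula \eqref{eq:rho} gives
$$2\ip{\tau,\rho}=\sum x(e_j)_{ba}^2(r_{ba}-1)(b-a)+\sum\theta^-(e_j)_{ba}^2(b-a).$$
Our ordering ensures $(r_{ba}-1)(b-a)\geq r_{ba}-1$, and (i) follows. The argument for (i) used nothing about the inner product on $\fn$.

Finally, $(\sqrt r-1)^2\leq r-1-\log r$ gives $|S_1(Y)|^2\leq|\theta(Y)-x(Y)|^2\leq2R(Y,Y)$. For $Z\in\fp$ the matrix $x=x(Z)$ is symmetric, so $\ip{S_0(Z),S_1(Z)}=\sum x_{ba}^2(\sqrt{r_{ba}}-1)\geq0$.
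\end{proof}

If $\ell=0$, then \eqref{eq:der}, \eqref{eq:tau} and (i) immediately give
\begin{equation}\label{eq:standard}
\sigma\leq\sqrt{\varrho_m}\,\eN .
\end{equation}

\subsection*{Removing the term $\Lambda$}
In general, \eqref{eq:ell} allows $\ell$ to be much larger than $\eN$, and the term $\ip{\Lambda,\tau}$ in \eqref{eq:tau} has no sign. We therefore change the inner product on $\fn$.

\begin{prop}\label{prop:prox}
Suppose $0<\ell\leq\frac12$, and let $\varrho\geq\varrho_m$ be positive. There are real numbers $\sigma',\Delta,\lambda,K$ and symmetric operators $\tau',\rho$, with $|\rho|^2\leq\varrho$, such that the following hold.
\begin{enumerate}
\item[(i)] $0\leq\sigma'\leq\ip{\tau',\rho}$, \ $|\tau'|^2\leq\Delta$, \ and \ $2(\sigma-\sigma')\leq\ell\varrho\Delta$.
\item[(ii)] $\eN^2\geq\Delta+2\ell\lambda$ \ and \ $K\geq1-\lambda-|\tau'|$.
\item[(iii)] If $K>0$, there is an operator $\hat J$ with $\ip{\hat J,\rho}\geq1$ such that, for $0<k\leq K$,
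$$\eN^2\geq\Delta+\ell\Big(2\ip{\tau',\hat J}+k|\hat J|^2+\frac{k-1/k}{\varrho}\Big).$$
In particular, $(k-\ell)\Delta\leq k\eN^2+\ell(1-k^2)/\varrho$.
\item[(iv)] If $\lambda<0$, then $K\geq\frac34-\eN^2$.
\end{enumerate}
\end{prop}

\begin{proof}
For symmetric $W$, consider the inner product $\ip{e^{-W}\cdot,\cdot}$. Transporting it to the given one by $e^{-W/2}$ replaces $\nu$ and $\theta_j$ by
$$\nu'=e^{-W/2}\nu(e^{W/2}\cdot,e^{W/2}\cdot),\qquad\theta_j'=e^{-W/2}\theta_je^{W/2}.$$
Let $\Gamma',\tau',\sigma'$ be the corresponding quantities. On the symmetric space of inner products, where our point is at distance $|W|$ from the given one, the function
$$\mathcal E=\tfrac14|\nu'|^2+\tfrac12\sum_j|\theta_j'|^2-\tr W$$
has gradient $-\Gamma'$. Put $t=\ell\varrho/2$ and let $W$ minimize the proper function $\mathcal E+|W|^2/(2t)$. Then $W=t\Gamma'$. Let $\rho$ be given by Lemma \ref{lem:sigma}(i) for the new inner product, so that $0\leq\sigma'\leq\ip{\tau',\rho}$.

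Work in an orthonormal eigenbasis of $W$, with eigenvalues $w_a$. Give each entry $(\nu')_{ab}^c$ the mass $\mu=\frac14((\nu')_{ab}^c)^2$ and the weight $u=w_c-w_a-w_b$. Give each entry $(\theta'_j)_{ba}$ the mass $\mu=\frac12(\theta'_j)_{ba}^2$ and the weight $u=w_b-w_a$. The corresponding masses for $\nu$ and $\theta_j$ are $\mu e^u$. Hence
$$\ip{\Gamma-\Gamma',W}=I_\nu+I_\theta,$$
where $I_\nu$ and $I_\theta$ are the sums of the non-negative numbers $\mu u(e^u-1)$ over the two kinds of entries. Define
$$\Delta=|\tau'|^2+2\ip{\Ric_{\nu'},\tau'}+2I_\theta/t.$$
All three terms are non-negative, by \eqref{eq:der}. Summing over the entries of the $\theta_j'$,
$$\sigma-\sigma'=\sum\mu(e^u-1)\leq\sum\mu ue^u=t\ip{\tau',\Gamma'}+I_\theta\leq t\Delta.$$
This proves (i).

Let $\lambda$ be the least eigenvalue of $\Gamma'$. Let $Z$ be a corresponding vector of our eigenbasis, and define $K$ and $J$ as in Lemma \ref{lem:adZ}, for $\nu'$. Theorem \ref{thm:beta} gives $|\Ric_{\nu'}+\Id|\geq|\beta|$. Combining this with $|\Gamma+\Lambda|^2\geq|\Gamma'|^2+2\ip{\Gamma-\Gamma'+\Lambda,\Gamma'}$, we obtain
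\begin{equation}\label{eq:prox}
\eN^2\geq\Delta+2I_\nu/t+2\ell\lambda.
\end{equation}
Also $\lambda=\Gamma'(Z,Z)\geq-K+1-|\tau'|$. This proves (ii).

The entries of $\nu'$ having $Z$ as one of their two arguments have total mass $K$. Summing over these entries,
$$t\big(\ip{\Gamma',J}-K\lambda\big)=\sum\mu u\leq\sqrt{KI_\nu},$$
by Cauchy--Schwarz and the inequality $u^2\leq u(e^u-1)$ for $u\geq0$. Put $\hat J=J/K$. Lemma \ref{lem:adZ} now gives $\ip{\hat J,\rho}\geq1$ and
$$2\lambda\geq2\ip{\tau',\hat J}+K|\hat J|^2+\frac K\varrho-\frac2t\sqrt{I_\nu/K}.$$
Insert this in \eqref{eq:prox} and use $I_\nu-\ell\sqrt{I_\nu/K}\geq-\ell^2/(4K)$. This gives the first inequality in (iii) for $k=K$, and its right side is increasing in $k$. The second follows from $2\ip{\tau',\hat J}+k|\hat J|^2\geq-\Delta/k$.

If $\lambda<0$, then (ii) gives $|\tau'|^2\leq\eN^2-\lambda$. Hence $K\geq1+|\tau'|^2-|\tau'|-\eN^2$, which proves (iv).
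\end{proof}

\begin{cor}\label{cor:sigma}
If $(1+\varrho_m)\eN^2\leq\frac1{12}$, then $\sigma+2\ell\leq2\sqrt{1+\varrho_m}\,\eN$.
\end{cor}

\begin{proof}
By \eqref{eq:standard} we may assume $\ell>0$. Put $\varrho=1+\varrho_m$ and $\eta=\sqrt\varrho\,\eN$. Then $\ell\leq\eta^2/2$ by \eqref{eq:ell}. We have $\Delta\leq2\eN^2$: use (ii) if $\lambda\geq0$, and use (iv) and (iii) with $k=\frac23$ if $\lambda<0$. So (i) gives $\sigma+2\ell\leq\sqrt2\,\eta+\eta^4/2+\eta^2\leq2\eta$.
\end{proof}

\section{Semi-simple and compact directions}\label{sec:ss}

We now study equation \eqref{eq:base} on $P$. We use two standard formulas for Killing fields:
\begin{gather}
2\ip{\nabla_XY,Z}=\ip{[X,Y],Z}+\ip{[Y,Z],X}+\ip{[X,Z],Y},\label{eq:koszul}\\
\ric(X,X)=|\nabla X|^2-\tfrac12\triangle|X|^2.\label{eq:bochner}
\end{gather}

\begin{prop}\label{prop:compact}
If $\sigma+\ell+\eP<1$, then $\fh$ contains $\fz_0$ and every compact simple ideal of $\fu$.
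\end{prop}

\begin{proof}
Consider a line in $\fz_0$ or a compact simple ideal, with a basis $\{X_a\}$ orthonormal for an invariant inner product. The function $\sum|X_a|^2$ is constant on $P$. By \eqref{eq:bochner}, \eqref{eq:base} and Lemma \ref{lem:sigma}(ii),
$$0\leq\sum\ric_P(X_a,X_a)\leq(\sigma+\ell+\eP-1)\sum|X_a|^2.\qedhere$$
\end{proof}

\begin{prop}\label{prop:noncompact}
There is a universal $\eta>0$ such that, if $\eP\leq\eta$ and $\sigma+2\ell\leq\eta^2$, then $\fk\cap\fl\subset\fh$ for every non-compact simple ideal $\fl$ of $\fu$.
\end{prop}

The proof takes up the rest of this section. Fix $\fl$. \emph{Within this section} $\fl=\fk\oplus\fp$ denotes its Cartan decomposition, and $p=\dim\fp$. We give $\fl$ the inner product $\ip{\cdot,\cdot}$ equal to its Killing form on $\fp$ and to minus its Killing form on $\fk$, with $\fk\perp\fp$. Sums over $\fk$, $\fp$ or $\fl$ run over orthonormal bases adapted to this decomposition. Recall that
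\begin{equation}\label{eq:cas}
\sum_{X\in\fp}(\ad X)^2Z=\tfrac12Z=-\sum_{X\in\fk}(\ad X)^2Z\qquad(Z\in\fp).
\end{equation}

Let $\alpha:T_oP\to\fp$ be induced by the projection $\fu\to\fp$. The form $\tr x(\cdot)x(\cdot)$ is invariant and $\fk$ acts irreducibly on $\fp$. Hence there is $s_0\geq0$ with
$$\ip{S_0(Y),S_0(Z)}=s_0\ip{\alpha Y,Z}\qquad(Y\in\fu,\ Z\in\fp).$$
Put $s=s_0+\frac12$. From now on we use the metric $h=g_P/s$ on $P$, and rescale the $e_j$ to be $h$-orthonormal.

\subsection*{Bochner identities}
Let $\gamma:T_oP\to\fl$ be the adjoint of evaluation of Killing fields at $o$. Subscripts $\fk,\fp$ denote components of $\fl$-valued tensors. Put
$$\Xi=\gamma-\alpha,\qquad Y_0=|\gamma_\fk|^2=\sum_{X\in\fk}h(X,X).$$
We must show that $Y_0=0$. Since $\alpha\gamma^t$ is the projection of $\fl$ onto $\fp$,
\begin{equation}\label{eq:pair}
\sum_j\alpha e_j\otimes\gamma e_j=\sum_{Z\in\fp}Z\otimes Z,\qquad|\Xi|^2=|\gamma|^2+|\alpha|^2-2p.
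\end{equation}

As $H$ fixes the Cartan involution, there is an equivariant map from $P$ to the symmetric space of $\fl$ whose differential at $o$ is $\alpha$. We write $\nabla\alpha$ for its Hessian, a symmetric tensor. The map relates corresponding Killing fields, and differentiating this relation gives
\begin{equation}\label{eq:hess}
\nabla\alpha(e,X)+\alpha(\nabla_eX)=[\alpha e,X^\fk]\qquad(e\in T_oP,\ X\in\fu).
\end{equation}
By \eqref{eq:koszul} and unimodularity, $\sum\nabla_{e_j}e_j=0$ at $o$. So \eqref{eq:bal} says that the map is harmonic. Its energy density is constant, and the Bochner formula of \cite{ES} reads
\begin{equation}\label{eq:ES}
\sum_{Z\in\fp}\ric(\alpha^tZ,\alpha^tZ)=-|\nabla\alpha|^2-\sum_{i,j}|[\alpha e_i,\alpha e_j]|^2.
\end{equation}

Define $\fl$-valued bilinear forms on $T_oP$ by
$$\ip{\Omega(e,e'),X}=h(\nabla_eX,e'),\qquad b(e,e')=[\alpha e,\gamma e'].$$
Let $b^+$ and $b^-$ be the symmetric and skew parts of $b$, and set
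$$\Theta=\Omega-2b^-,\qquad\Psi=\Omega_\fk-b_\fk^-.$$

\begin{lemma}\label{lem:id}
We have
$$\sum_{X\in\fl}\ric(X,X)=|\Theta|^2-p,\qquad\sum_{X\in\fk}\ric(X,X)=|\Psi|^2-|b_\fk^+|^2.$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of $\fl$ onto $\fk$ or onto $\fp$. For $w\in\fu$ we have $\Pi(\ad w)^t+(\ad w)\Pi=\ad(\alpha w)$ on $\fl$. Hence
$$\sum_{X\in\Pi\fl}\Big(h([e,X],[w,X])+h([e,[w,X]],X)\Big)=\tr\big(\gamma\gamma^t\ad e\ \ad(\alpha w)\big).$$
Take $e=e_j$ and either $w=e_j$ or $w=\alpha e_j$, and sum over $j$. The symmetric part of $\sum\ad e_j^\fk\ad(\alpha e_j)$ vanishes by \eqref{eq:bal}. So in both cases the sum is $\sum\tr(\gamma\gamma^t(\ad\alpha e_j)^2)=|b|^2$.

The Laplacian at $o$ is $\sum e_j^2$. Thus the choice $w=e_j$, together with \eqref{eq:bochner}, gives
$$\sum_{X\in\Pi\fl}\ric(X,X)=|\Pi\Omega|^2-|b|^2.$$
The choice $w=\alpha e_j$, together with \eqref{eq:koszul}, gives
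$$2\sum_j\sum_{X\in\Pi\fl}\ip{\Omega(e_j,X),[\alpha e_j,X]}=|b|^2+\sum_j\sum_{X\in\Pi\fl}h\big((\ad X)^2\alpha e_j,e_j\big).$$
By \eqref{eq:cas} and \eqref{eq:pair}, this means
$$2\ip{\Omega,b_\fk}=|b|^2+p/2,\qquad2\ip{\Omega,b_\fp}=|b|^2-p/2.$$
Pairing $b$ with its transpose and using \eqref{eq:pair} once more, we find $|b_\fk^-|^2=|b_\fk^+|^2+p/2$ and $|b_\fp^-|=|b_\fp^+|$. Therefore $|\Theta|^2=|\Omega|^2-2|b|^2+p$ and $|\Psi|^2=|\Omega_\fk|^2-|b|^2+|b_\fk^+|^2$, and the lemma follows.
\end{proof}

\subsection*{A coercive combination}
Set
$$\mathcal R=\sum_{X\in\fl}\ric(X,X)-\sum_{Z\in\fp}\ric(\alpha^tZ,\alpha^tZ)+p-|\alpha|^2.$$
Choose orthonormal bases $\{Z_i\}$ of $\fp$ and $\{X_a\}$ of $\fk$ with $\alpha\alpha^tZ_i=x_i^{-1}Z_i$ and $h(X_a,X_b)=y_a\delta_{ab}$. The vectors $f_i=\sqrt{x_i}\,\alpha^tZ_i$ form an orthonormal basis of $(\ker\alpha)^\perp$, with $\alpha f_i=Z_i/\sqrt{x_i}$ and $\gamma f_i=\sqrt{x_i}Z_i$. The values of the $X_a$ at $o$ lie in $\ker\alpha$. Let $\varphi=\gamma_\fp|_{\ker\alpha}$. Then
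$$|\Xi_\fp|^2=\sum_i(x_i+x_i^{-1}-2)+|\varphi|^2,\qquad|\Xi_\fk|^2=Y_0=\sum_ay_a.$$
Put $\mathcal M=|\Xi_\fp|^2+\sum_a\min(y_a,y_a^2)\leq|\Xi|^2$.

\begin{lemma}\label{lem:coercive}
For a universal $c_1\in(0,\frac12]$,
$$\mathcal R+\tfrac12|\Xi|^2\geq c_1\mathcal M,\qquad\mathcal R\geq\tfrac12|\nabla\alpha|^2+|\Theta_\fp|^2-Y_0.$$
\end{lemma}

\begin{proof}
All sums below run over triples $(i,j,a)$, and we suppress these indices. Put
$$c=\ip{[Z_i,Z_j],X_a},\qquad y=y_a,\qquad t=x_i+x_j,\qquad z=\frac t{2\sqrt{x_ix_j}}\geq1.$$
For fixed $i$ the $c^2$ sum to $\frac12$, and for fixed $a$ they sum to at most $1$. The $X_a$-components of $b^-(f_i,f_j)$ and $b^+(f_i,f_j)$ are $zc$ and $d=c(x_j-x_i)/(2\sqrt{x_ix_j})$. Write that of $\Psi(f_i,f_j)$ as $zu$. Then that of $\Theta(f_i,f_j)$ is $z(u-c)$.

Let $P_{ij}=\ip{\nabla\alpha(f_i,X_a),Z_j}$. Equation \eqref{eq:hess} gives
\begin{equation}\label{eq:P}
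\sqrt{x_j}\,P_{ij}=d-zu,\qquad\sqrt{x_i}\,P_{ji}=d+zu.
\end{equation}
If $y=0$, then $P_{ij}=P_{ji}=0$, so $u=d=0$, and we set $L=0$. Otherwise set $L=(P_{ij}^2+P_{ji}^2)/y$. Since $\nabla\alpha$ is symmetric, $\sum L\leq|\nabla\alpha|^2$. Put $v=z^2u$. In the expansion of $P_{ij}^2+P_{ji}^2$ by \eqref{eq:P}, the cross term is a non-negative multiple of $uc$. Hence
\begin{equation}\label{eq:L}
L\geq\frac{4v^2}{ty}\qquad\text{whenever }vc>0.
\end{equation}

By Lemma \ref{lem:id} and \eqref{eq:ES},
$$\mathcal R=|\Theta|^2+|\nabla\alpha|^2+\sum\Big(\frac{4}{t^2}-\frac4t\Big)z^2c^2.$$
Let $\mu=\min(1,2/t)$ and $r=1-\mu$, so that $r^2\leq(1-2/t)^2$. Keeping only the components of $\Theta_\fk$ on $(\ker\alpha)^\perp$, we get
\begin{equation}\label{eq:R}
\mathcal R\geq|\Theta_\fp|^2+|\nabla\alpha|^2+\sum\big(z^2(u-rc)^2-2\mu vc\big).
\end{equation}
We have $\mu^2t=\min(t,4/t)\leq2$. So \eqref{eq:L} gives $L/2-2\mu vc\geq-yc^2$, and the second inequality of the lemma follows.

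For the first, put $F=L-2\mu vc+yc^2/2$ and
$$w=\frac{x_i+x_i^{-1}+x_j+x_j^{-1}-4}2=\frac{(t-2)^2}{2t}+\frac{2(z^2-1)}t,$$
and let $\Phi=z^2(u-rc)^2+F+wc^2$. By \eqref{eq:R},
$$\mathcal R+\tfrac12|\Xi|^2\geq\sum\Phi+\tfrac12|\varphi|^2+\tfrac12\Big(Y_0-\sum yc^2\Big).$$
By \eqref{eq:L}, $F\geq(2-\mu^2t)yc^2/4\geq0$. Thus $\sum\Phi\geq\sum wc^2=\frac12(|\Xi_\fp|^2-|\varphi|^2)$, and it only remains to show that $\min(y,y^2)c^2\leq C\Phi$ for each triple.

By homogeneity we may take $c=1$. If $t\notin[1,4]$ or $v\leq y/8$, then $F\geq y/4$ and we are done. Otherwise $z^2\leq1+2w$ and $r^2\leq\min(1,2w)$, so
$$y<8z^2u\leq8z\cdot z|u-r|+8z^2r\leq C(\sqrt\Phi+\Phi).$$
This also gives $\min(y,y^2)\leq C\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noncompact}]
In terms of $h$, equation \eqref{eq:base} reads $\ric=-sh+A+\Lambda_P+sE$, with
$$|E|\leq\eta,\qquad\tr(R+\Lambda_P)\leq s\eta^2,\qquad|S_1|^2\leq2s\eta^2.$$

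\emph{Step 1: $\mathcal M$ is small.} By Lemma \ref{lem:sigma}(ii),
$$\sum_{X\in\fl}(A+\Lambda_P)(X,X)\leq s_0p+s\eta^2\|\gamma\|^2.$$
For a unit vector $Z\in\fp$ and $e=\alpha^tZ=Z(o)-\Xi_\fp^tZ$, we have $A(e,e)\geq2\ip{S_0(e)+S_1(e),S_0(Z)}-s_0$. Summing, and using Lemma \ref{lem:sigma}(iii),
$$\sum_{Z\in\fp}A(\alpha^tZ,\alpha^tZ)\geq2s_0|\alpha|^2-s_0p-2\sqrt{s_0}\,|S_1|\,|\Xi_\fp|.$$
Since $2s_0+1=2s$, these two bounds and \eqref{eq:pair} give
$$\mathcal R+s|\Xi|^2\leq s\big(\eta^2\|\gamma\|^2+3\eta|\Xi_\fp|+\eta|\gamma^t\gamma-\alpha^t\alpha|\big).$$
Now $\|\alpha\|\leq1+|\Xi_\fp|$ and $|\gamma_\fk^t\gamma_\fk|=(\sum y_a^2)^{1/2}\leq\sqrt{\mathcal M}+\mathcal M$. Writing $\gamma_\fp=\alpha+\Xi_\fp$, we see that the right side is at most $Cs\eta(1+\mathcal M)$. By Lemma \ref{lem:coercive}, the left side is at least $(c_1+s-\frac12)\mathcal M\geq2c_1s\mathcal M$. For small $\eta$ we conclude that
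$$\mathcal M\leq C\eta,\qquad\mathcal R\leq Cs\eta,\qquad\tfrac12\leq x_i\leq2.$$

\emph{Step 2: derivative bounds.} On $\fk$ we have $A=R$, so the equation gives $\sum_{X\in\fk}\ric(X,X)\leq-sY_0/2$. Also $b_\fk^+$ is the symmetric part of $[\alpha\,\cdot,\Xi_\fp\,\cdot]$. So Lemma \ref{lem:id} yields
\begin{equation}\label{eq:Y}
|\Psi|^2+\tfrac12sY_0\leq|b_\fk^+|^2\leq\tfrac12\|\alpha\|^2|\Xi_\fp|^2\leq C\eta.
\end{equation}
As $s\geq\frac12$, the second inequality of Lemma \ref{lem:coercive} now gives
\begin{equation}\label{eq:D}
|\nabla\alpha|^2+|\Theta_\fp|^2\leq Cs\eta.
\end{equation}

\emph{Step 3: $|b_\fk^+|^2$ is small relative to $sY_0$.} By \eqref{eq:P}, $d^2\leq P_{ij}^2+P_{ji}^2=yL$. The remaining components of $b_\fk^+$ are $\frac12[\alpha f_i,\varphi V]$ with $V\in\ker\alpha$. Hence
\begin{equation}\label{eq:bplus}
|b_\fk^+|^2\leq Y_0|\nabla\alpha|^2+\tfrac12|\varphi|^2.
\end{equation}
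To bound $\varphi$, pair $[X_a,Z_i]=\nabla_{X_a}Z_i-\nabla_{Z_i}X_a$ with $V\in\ker\alpha$. We have $Z_i(o)=\sqrt{x_i}f_i+\varphi^tZ_i$, and $b$ vanishes on $\ker\alpha\times\ker\alpha$. Using the skew-symmetry of $\nabla X_a$ and \eqref{eq:hess}, we obtain
$$\ip{[X_a,Z_i],\varphi V}=\ip{\Theta(X_a,V),Z_i}-x_i\ip{\nabla\alpha(V,X_a),Z_i}-\ip{\Psi(\varphi^tZ_i,V),X_a}.$$
Square this and sum over $a$, $i$ and an orthonormal basis of $\ker\alpha$. By \eqref{eq:cas},
$$\tfrac12|\varphi|^2\leq3\big(Y_0|\Theta_\fp|^2+4Y_0|\nabla\alpha|^2+|\Psi|^2|\varphi|^2\big).$$
By \eqref{eq:Y}, the last term can be absorbed on the left. Then \eqref{eq:D} and \eqref{eq:bplus} give $|b_\fk^+|^2\leq Cs\eta Y_0$. Comparing with \eqref{eq:Y}, we find $Y_0=0$ once $\eta$ is smaller than a universal constant.
\end{proof}

\section{The general homogeneous setting}\label{sec:general}

We return to the notation $\fs=\fk\oplus\fp$ of Section \ref{sec:nil}.

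\begin{lemma}\label{lem:top}
If $\df_G(M)<1$ and $\fh=\fc$, then $H$ is a maximal compact subgroup of $G$, and $M$ is a solvmanifold diffeomorphic to $\mathbb R^n$.
\end{lemma}

\begin{proof}
We first show that $N$ contains no circle. The maximal compact subgroup of $N$ is a torus which is normal, hence central, in $G$. A circle in it would give a periodic Killing field $U$ of constant length one, and $\ric(U,U)\geq0$ by \eqref{eq:bochner}. For any vector field $X$, the function $(\mathcal L_Xg)(U,U)=2U(g(X,U))$ vanishes somewhere on each closed orbit. This would force $\df_G(M)\geq1$.

Let $H'\supset H$ be a maximal compact subgroup; it is connected. By the above, $\fh'$ injects into $\fu$, and its image contains $\fc$. Let $Y$ be in this image, with $Y^\fk=0$. Its eigenvalues on $\fs$ and on the composition factors of $\fn$ are purely imaginary. The former gives $Y^\fp=0$, and then the latter gives $Y\in\fz_0$. Thus $\fh'=\fh$ and $H'=H$, so $M$ is diffeomorphic to $\mathbb R^n$.

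Finally, write $\fs=\fk\oplus\fs'$ with $\fs'$ an Iwasawa subalgebra. The preimage of $\fz\oplus\fs'$ in $\fg$ is solvable and spans $\fg$ together with $\fh$. The corresponding group of isometries has an open orbit, and is therefore transitive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Proposition \ref{prop:split}, $\eP^2<c$ and $(1+\varrho_m)\eN^2<c$. For $c\leq\frac1{12}$, Corollary \ref{cor:sigma} gives $\sigma+2\ell\leq2\sqrt c$. If $c$ is a sufficiently small universal constant, Propositions \ref{prop:compact} and \ref{prop:noncompact} show that $\fh=\fc$. Now apply Lemma \ref{lem:top}. The version in terms of $n$ follows from $1+\varrho_m\leq n^3$.
\end{proof}

\section{Solvmanifolds}\label{sec:solv}

We now prove the first assertion of Theorem \ref{thm:solv}.

\subsection*{Choice of the transitive group}
\begin{lemma}
Under the hypothesis of Theorem \ref{thm:solv}, there is a closed, connected, transitive subgroup $G'\subset G$ with compact Levi factor such that $\df_{G'}(M)\leq\df_G(M)$.
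\end{lemma}

\begin{proof}
Let $\mathcal F$ be the compact manifold of preimages in $\fg$ of the minimal parabolic subalgebras of $\fg/\mathrm{rad}\,\fg$. The group $G$ is transitive on $\mathcal F$, and the closure of the $G$-orbit of any probability measure on $\mathcal F$ contains a point mass \cite{Fu}. The given amenable subgroup $G_1$ fixes a probability measure. Its $G$-orbit is compact, because $G=HG_1$. So the measure is a point mass, at some $\fg'\in\mathcal F$.

Let $G'\supset G_1$ be the identity component of the stabilizer of $\fg'$. Its Lie algebra is $\fg'$, whose Levi factor is compact. Since $\mathrm{Aut}(\fg)$ acts on $\mathcal F$ and $G$ is transitive there, every derivation of $\fg$ is the sum of an inner one and one preserving $\fg'$. Hence a vector field normalizing $\fg$ can be changed by a Killing field so as to normalize $\fg'$.
\end{proof}

We replace $G$ by $G'$, so that all simple ideals of $\fu$ are compact. Write $\delta=\delta_n$; then $\eP^2+\eN^2<\delta\leq1$. By Proposition \ref{prop:compact} and Lemma \ref{lem:top}, it suffices to derive a contradiction from
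\begin{equation}\label{eq:contra}
\sigma+\ell+\eP\geq1.
\end{equation}

This inequality forces $\fq\neq0$, so $m\leq n-1$. If $\ell=0$, then \eqref{eq:standard} and Cauchy--Schwarz give $1\leq(1+\varrho_{n-1})(\eP^2+\eN^2)$, a contradiction.

So assume $\ell>0$. Then $\dim\fq\geq2$, and $1\leq m\leq r:=n-2$. Put $\varrho=\varrho_r$. We have $\delta=1/(1+\varrho_{r+1})$, and \eqref{eq:ell} gives
$$\ell\leq\ell_*:=\frac{1+\varrho_{r-1}}{2(1+\varrho_{r+1})}\leq\frac12.$$

\subsection*{The case $r\leq4$}
We have $\rho\geq-\frac{r-1}2\Id$ and $|\Lambda|\leq\ell$. So Lemma \ref{lem:sigma}(i) gives
$$|\tau|^2+2\ip{\Lambda,\tau}\geq2\delta\ip{\tau+\Lambda,\rho}-\delta^2\varrho-\ell^2\geq2\delta\sigma-(r-1)\delta\ell-\delta^2\varrho-\ell^2.$$
Combine this with \eqref{eq:tau}, \eqref{eq:contra}, $\eP^2\geq2\delta\eP-\delta^2$ and $\delta(1+\varrho)\leq1$. The result is
$$\eP^2+\eN^2\geq\delta+\ell\Big(\frac2{1+\varrho_{r-1}}-(r+1)\delta-\ell_*\Big).$$
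For $r=1,2,3,4$ the bracket equals $\frac13,\frac56,\frac{13}{24},\frac5{66}$. This is a contradiction.

\subsection*{The case $r\geq5$}
Apply Proposition \ref{prop:prox}, and let $\phi(k)=1+1/k-2k$, which is non-negative on $(0,1]$. We postpone the proof of the following numerical fact.

\begin{lemma}\label{lem:num}
There is $k\in(0,1]$ with $\ell\leq(1-\ell)k$ and $\ell\phi(k)\leq1-\varrho^{-1}-\varrho\delta$, such that either $\lambda\geq2/\varrho$ or $K\geq k$.
\end{lemma}

We claim that
\begin{equation}\label{eq:sharp}
\varrho\,\eN^2\geq2(\sigma+\ell)-1-\ell\phi(k).
\end{equation}
By Proposition \ref{prop:prox}(i), $\varrho\Delta\geq(1-\ell)\varrho|\tau'|^2+2(\sigma-\sigma')$. If $\lambda\geq2/\varrho$, part (ii) then gives
$$\varrho\,\eN^2\geq(1-\ell)\sigma'^2-2\sigma'+2\sigma+4\ell\geq2\sigma+4\ell-\frac1{1-\ell}\geq2(\sigma+\ell)-1.$$
If $K\geq k$, part (iii) gives
$$\varrho\,\eN^2\geq\varrho\big((1-\ell)|\tau'|^2+2\ell\ip{\tau',\hat J}+\ell k|\hat J|^2\big)+2(\sigma-\sigma')+\ell(k-1/k).$$
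The quadratic form in $(\tau',\hat J)$ is positive semi-definite, as $\ell\leq(1-\ell)k$. It therefore does not increase when $\tau'$ and $\hat J$ are projected onto $\mathbb R\rho$. So the first term on the right is at least
$$(1-\ell)\sigma'^2+2\ell\sigma'+\ell k\geq2\sigma'-1+\ell+\ell k.$$
This proves \eqref{eq:sharp}. With \eqref{eq:contra} and Lemma \ref{lem:num}, we arrive at the contradiction
$$\varrho(\eP^2+\eN^2)\geq\varrho\eP^2-2\eP+1-\ell\phi(k)\geq1-\varrho^{-1}-\ell\phi(k)\geq\varrho\delta.$$

\begin{proof}[Proof of Lemma \ref{lem:num}]
By Proposition \ref{prop:prox}, $K\geq1-2/\varrho-\sqrt\delta$ if $0\leq\lambda<2/\varrho$, and $K\geq\frac34-\delta$ if $\lambda<0$. For $5\leq r\leq10$, the following values of $k$ lie below both bounds and have the other required properties.
$$\begin{array}{c|cccccc}
r&5&6&7&8&9&10\\\hline
\varrho&10&17.5&28&42&60&82.5\\
1/\delta&18.5&29&43&61&83.5&111\\
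k&.56&.69&.72&.73&.73&.74\\
\ell_*\leq&.163&.190&.216&.238&.258&.275\\
\ell_*\phi(k)\leq&.272&.204&.205&.217&.235&.240\\
1-\varrho^{-1}-\varrho\delta\geq&.359&.339&.313&.287&.264&.244
\end{array}$$

For $r\geq11$, put $x=1/(r+2)$ and $k=1-2x$. The quantities $x^2\varrho$ and $x^3\varrho$ increase with $r$, so $x^2\varrho\geq0.65$ and $x^3\varrho\geq0.05$. From the definitions, $\ell_*\leq\frac12-2x$ and $\varrho\delta\leq\varrho_r/\varrho_{r+1}=1-3x$. Hence $\ell\leq(1-\ell)k$, and
$$\ell\phi(k)\leq\frac{1-4x}{1-2x}\,x(3-4x)\leq3x-4x^2\leq1-\varrho^{-1}-\varrho\delta.$$
If $0\leq\lambda<2/\varrho$, then $K\geq1-2\varrho^{-1}-\varrho^{-1/2}\geq k$. Finally, suppose $\lambda<0$ and $K<1$. Proposition \ref{prop:prox}(iii) gives
$$(K-\ell)|\tau'|^2\leq\frac{K+(1-K^2)/2}\varrho\leq\frac1\varrho.$$
As $K-\ell\geq\frac14+2x-\varrho^{-1}$, we have $4x^2\varrho(K-\ell)\geq0.65+0.4-4x^2>1$. Thus $|\tau'|\leq2x$, and $K\geq1-|\tau'|\geq k$.
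\end{proof}

\section{Examples}\label{sec:ex}

For $m\geq2$, let $N_0$ be the operator on $\mathbb R^m$ which sends the $a$-th basis vector to $\sqrt{a(m-a)}$ times the next one. Then $[N_0,N_0^t]=2\rho$ and $|N_0|^2=2\varrho_m$, and $N_0,N_0^t$ generate the irreducible representation of $\mathfrak{sl}_2\mathbb R$. For $0<t<1$ and $\kappa>0$, the element $\theta=\kappa(N_0-tN_0^t)$ is elliptic, so it generates a circle in $GL_m\mathbb R$. We have
$$|S(\theta)|^2=\kappa^2(1-t)^2\varrho_m,\qquad\tau=\tfrac12[\theta,\theta^t]=\kappa^2(1-t^2)\rho.$$

\begin{example}
For every $n$ and every $\delta>\delta_n$, there is a solvable Lie group $G$, diffeomorphic to $S^1\times\mathbb R^{n-1}$, with a left-invariant metric of defect less than $\delta$.
\end{example}

\begin{proof}
For $n\leq2$ we have $\delta_n=1$, and the flat $S^1\times\mathbb R^{n-1}$ will do. Otherwise let $m=n-1$ and $G=S^1\ltimes\mathbb R^m$, where $\theta$ is a unit vector orthogonal to $\mathbb R^m$. The Ricci operator is $-|S(\theta)|^2$ on $\mathbb R\theta$ and $\tau$ on $\mathbb R^m$. Dilations of $\mathbb R^m$ are automorphisms of $G$. A suitable multiple $X$ of their generator has $\mathcal L_Xg=g$ on $\mathbb R^m$ and $\mathcal L_Xg(\theta,\cdot)=0$. Hence
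$$\df_G\leq(1-|S(\theta)|^2)^2+|\tau|^2.$$
Take $\kappa^2=\delta_n$ and let $t\to0$. The right side tends to $\delta_n^2+\delta_n^2\varrho_m=\delta_n$.
\end{proof}

This completes the proof of Theorem \ref{thm:solv}. As $t\to0$ the circle opens up, and the brackets converge to that of the standard filiform nilsoliton.

\begin{example}
For $n\geq4$ and $\varepsilon>6/((n-1)(n-2))$, there is a solvmanifold diffeomorphic to $S^1\times\mathbb R^{n-1}$ with $\|\Ric+\Id\|<\varepsilon$.
\end{example}

\begin{proof}
Let $m=n-2$, and choose $\kappa$ so that $|S(\theta)|=1$. Extend $S^1\ltimes\mathbb R^m$ by an orthogonal unit vector which commutes with $\theta$ and acts on $\mathbb R^m$ by $m^{-1/2}\Id$. Then $\Ric+\Id$ equals $\tau$ on $\mathbb R^m$ and vanishes on the orthogonal complement. As $t\to0$, we have $\|\tau\|\to(m-1)/(2\varrho_m)=6/(m(m+1))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pinch}]
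The hypothesis gives $\df_G(M)\leq c'^2n^{-3}$ for $G=\mathrm{Isom}(M)_0$. Apply Theorem \ref{thm:general} with $c'^2<c$. For solvmanifolds, apply Theorem \ref{thm:solv} and note that $\delta_n\geq12n^{-3}$ for $n\geq3$. The last assertion is the preceding example.
\end{proof}

The argument of Section \ref{sec:solv} loses nothing, while Proposition \ref{prop:noncompact} loses a universal factor. This leaves the following problem open.

\begin{question}\label{q}
Is every homogeneous $n$-manifold with $\df_G(M)<\delta_n$ diffeomorphic to $\mathbb R^n$?
\end{question}

\end{document}
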